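\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand\ol{\overline}
\newcommand\cG{\mathcal G}
\newcommand\cP{\mathcal P}
\newcommand\fF{\mathfrak F}
\newcommand\sG{\mathsf G}
\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\HH{\mathbb H}
\newcommand\one{\mathbf 1}
\newcommand\ii{\mathbf i}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Extremal Gibbs measures for perfect matchings]{Extremal Gibbs Measures for Perfect Matchings on Planar Graphs and Hyperbolic Double Circle Packings}
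\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Gibbs measures for perfect matchings on infinite planar bipartite graphs, without assuming periodicity, amenability or bounded degree.

We prove that every nondegenerate extremal Gibbs measure is determinantal and is determined by one discrete meromorphic function. The measure is recovered from the function as a limit under generalized Temperley boundary conditions. The function satisfies a local geometric condition, and every function satisfying this condition comes from a determinantal Gibbs measure. The main tool is an analogue of Koebe's one-quarter theorem, valid with universal constants for every planar bipartite dimer model.

For nonamenable double circle packings we construct an infinite-dimensional family of extremal Gibbs measures, indexed by a discrete holomorphic function and a point of the circle at infinity.
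\end{abstract}

\maketitle

\section{Introduction}

A perfect matching, or dimer configuration, is a set of edges that covers each vertex of a graph once. On a finite weighted graph one samples it with probability proportional to the product of its weights. On an infinite graph this rule defines a convex set of Gibbs measures, and the basic problem is to describe its extreme points.

For doubly periodic planar bipartite graphs, Sheffield \cite{She} classified the translation-invariant ergodic Gibbs measures by their slope, and Kenyon, Okounkov and Sheffield \cite{KOS} computed them. Much less is known without translation invariance. The classical exception is the Edrei--Voiculescu theorem on lozenge tilings of a half-plane; see \cite{BO}.

In the hyperbolic plane the problem was taken up by Li \cite{Li} and Ray \cite{Ray}. They superpose a transient planar graph and its dual, and use circle packings to identify the boundary at infinity with the unit circle. Both obtain Gibbs measures from Temperley boundary conditions, indexed by a point of the circle. Li obtains a second family indexed by two points, and studies the extremity of both. These families are finite-dimensional, and they leave open what a general extremal measure looks like.

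We address this question for general planar bipartite graphs. Let $K$ be a real Kasteleyn matrix, and fix two white vertices $w_1,w_2$ on a common face. Consider complex functions $\Phi$ on the black vertices with $K\Phi=\delta_{w_1}+\ii\delta_{w_2}$. At any other white vertex $w$, the numbers $K(w,b)\Phi(b)$ are the sides of a closed polygon. We call $\Phi$ \emph{flat} if these polygons are strictly convex and their angles add up to $\pi$ in each face of the graph with $w_1,w_2$ deleted (Definition \ref{d:flat}). This is a discrete way to say that $\Phi$ has one pole and no zero.

We call a Gibbs measure \emph{nondegenerate} if, roughly, more than one dimer is expected to cross each nontrivial cut whose edges all have their white end on the same side (Definition \ref{d:gibbs}). This replaces the condition that the slope lie in the interior of the Newton polygon. On the square lattice, the hexagonal lattice and the double circle packing graphs below, it holds whenever the edge probabilities are bounded away from $0$.

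Our results are the following.

\begin{theorem}\label{t:main}
Let $\cG$ be an infinite, locally finite, simple, $3$-connected bipartite graph with positive edge weights, properly embedded in the plane with finite faces.
\begin{enumerate}
\item Under any extremal Gibbs measure, the covariance between a cylinder event and the height change along a dual path tends to $0$ as the path leaves every finite set, uniformly in the length of the path; see Theorem \ref{t:koebe} and Corollary \ref{c:dec}.
\item Every nondegenerate extremal Gibbs measure $\mu$ is determinantal, with a unique kernel $A$, and $\Phi_\mu=A(\cdot,w_1)+\ii A(\cdot,w_2)$ is flat; see Propositions \ref{p:kernel} and \ref{p:flat}.
\item The map $\mu\mapsto\Phi_\mu$ is injective. Along any exhaustion by domains, $\mu$ is the limit of the dimer measures with the Temperley boundary conditions defined by $\Phi_\mu$; see Theorem \ref{t:class}(2).
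\item Every flat function equals $A(\cdot,w_1)+\ii A(\cdot,w_2)$ for a kernel $A$ of some Gibbs measure; see Theorem \ref{t:class}(1).
\item Suppose $\cG$ is the superposition of a nonamenable polyhedral graph and its dual, both of bounded degree, with unit weights. Each discrete holomorphic function $F$ bounded away from $0$ and $\infty$, and each $\xi\in\partial\HH^2$ outside a countable set, gives a nondegenerate extremal Gibbs measure $\mu_{F,\xi}$. This measure determines $\xi$, and determines $F$ up to a scalar. The functions $F$ form an infinite-dimensional cone; see Theorem \ref{t:hyp}.
\end{enumerate}
\end{theorem}

Parts (2)--(4) play the role for planar dimers that Zachary's boundary laws \cite{Zac} play for spin systems on trees. They show that Temperley boundary conditions, suitably generalized, produce all nondegenerate extremal measures. Part (5) shows that in the hyperbolic plane a whole function is really needed as a parameter. Two things are not proved here. We do not decide in general which flat functions give extremal measures; on trees the corresponding question is the reconstruction problem. Also, degenerate measures are covered only by part (1).

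Several ingredients come from earlier work. Convex polygons built from a Kasteleyn matrix, the role of small cuts, and the correspondence with spanning trees of a Markov chain are due to Kenyon and Sheffield \cite{KS}, following \cite{KPW}. The angle condition is the one for circle patterns and t-embeddings \cite{KLRR,CLR,Gal}. Lemma \ref{l:forest}(1) adapts an argument of Hutchcroft \cite{Hut18}. The parameter $F$ in part (5) is analogous to the parametrization of obliquely reflected Brownian motions in \cite{BCMR}. The main new step is Theorem \ref{t:koebe}, which turns tail-triviality into a boundary condition for the inverse Kasteleyn matrix.

The paper is arranged as follows.
\begin{itemize}
\item Section \ref{s:def} introduces Kasteleyn matrices, Gibbs measures and flat functions.
\item Section \ref{s:koebe} proves the Koebe inequality and Theorem \ref{t:main}(1).
\item Section \ref{s:inv} constructs the kernel of an extremal measure and proves Theorem \ref{t:main}(2).
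\item Section \ref{s:temp} defines the boundary conditions and proves Theorem \ref{t:main}(3) and (4).
\item Section \ref{s:hyp} treats double circle packings and proves Theorem \ref{t:main}(5).
\end{itemize}

\section{Kasteleyn Matrices, Gibbs Measures and Flat Functions}\label{s:def}

In this section, we recall standard facts about dimers and introduce flat functions.

\subsection{Kasteleyn matrices}
Let $\Gamma$ be a plane bipartite graph with white vertices $W$, black vertices $B$ and edge weights $\nu>0$. Let $K(w,b)=\pm\nu(wb)$ on edges, and $K(w,b)=0$ otherwise. We call $K$ \emph{Kasteleyn} if the product of its signs along each cycle of length $2k$ enclosing $m$ vertices is $(-1)^{k+m+1}$. A face whose boundary walk has length $2k$ satisfies the \emph{face condition} if the product of the signs along this walk is $(-1)^{k+1}$. We use the following facts \cite{Kas,Ken}.
\begin{enumerate}
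\item[(K1)] Kasteleyn matrices exist. If $\Gamma$ is connected, $K$ is Kasteleyn if and only if every bounded face satisfies the face condition. If in addition $\Gamma$ is finite with an even number of vertices, the unbounded face then satisfies it too.
\item[(K2)] A matrix remains Kasteleyn when two vertices on a common face, or one vertex on the unbounded face, are deleted.
\item[(K3)] Let $\Gamma$ be finite with $|W|=|B|$, and let $K$ be Kasteleyn. Then $|\det K|$ is the total weight of the perfect matchings. If it is nonzero and $A=K^{-1}$, the random perfect matching $M$ satisfies
\begin{equation}\label{e:det}
\PP(S\subset M)=\prod_{i}K(w^i,b^i)\cdot\det A_S,\qquad A_S=[A(b^i,w^j)]_{i,j},
\end{equation}
for every finite set $S=\{w^ib^i\}$ of edges.
\end{enumerate}

\begin{assumption}\label{a:graph}
The graph $\cG$ is as in Theorem \ref{t:main}, $K$ is a Kasteleyn matrix for it, and $w_1\ne w_2$ are white vertices on a common face.
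\end{assumption}

This assumption is in force whenever $\cG$ appears. For a graph $\Gamma$ containing $w_1,w_2$ we write $\Gamma^\circ=\Gamma\setminus\{w_1,w_2\}$. Note that $\cG$ is one-ended and that $\cG^\circ$ is connected.

\subsection{Gibbs measures}
A probability measure on perfect matchings of $\cG$ is \emph{Gibbs} if, given the matching outside any finite set of edges, each completion has probability proportional to its weight. It is extremal if and only if it is tail-trivial \cite[Theorem 7.7]{Geo}. We write $\one_e$ for the indicator of $e\in M$, and $\mu(e)$ for its expectation under $\mu$.

\begin{definition}\label{d:gibbs}
\begin{enumerate}
\item A \emph{cut} is a set $U$ of vertices that contains at least two white vertices, omits at least two black vertices, and contains every neighbor of each of its black vertices. Let $\partial U$ be the set of edges with exactly one end in $U$. A Gibbs measure $\mu$ is \emph{nondegenerate} if $\sum_{e\in\partial U}\mu(e)>1$ for every cut $U$.
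\item A \emph{kernel} of $\mu$ is a function $A:B\times W\to\RR$ with $KA=I$ and $AK=I$ for which \eqref{e:det} holds.
\item An \emph{approximating sequence} consists of finite plane bipartite graphs $\Gamma_n$ with invertible Kasteleyn matrices $K_n$, such that each finite part of $\cG$, with its incident edges, faces and entries of $K$, appears unchanged in $\Gamma_n$ for large $n$.
\end{enumerate}
\end{definition}

Every weak limit point of the dimer measures of an approximating sequence is a Gibbs measure. Let $N(S)$ denote the set of neighbors of a vertex set $S$.

\begin{lemma}\label{l:crit}
Suppose $|N(S)|\ge|S|+2$ for every finite nonempty set $S$ of vertices of one color. Then every Gibbs measure with $\inf_e\mu(e)>0$ is nondegenerate.
\end{lemma}

\begin{proof}
We need only consider cuts with $\partial U$ finite. By one-endedness, $U$ or its complement is finite. The number of dimers in $\partial U$ is $|W\cap U|-|B\cap U|$ in the first case and $|B\setminus U|-|W\setminus U|$ in the second. It is at least $2$, because $N(B\cap U)\subset W\cap U$ and $N(W\setminus U)\subset B\setminus U$, and the two larger sets have at least two elements.
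\end{proof}

\subsection{Flat functions}
A \emph{corner} $(b,w,b')$ is a white vertex $w$ together with two consecutive edges $wb,wb'$. It belongs to the face between these edges. Given a real function $F$ on $B$ with no zeros, the corner is \emph{straight} if $K(w,b)F(b)$ and $K(w,b')F(b')$ have the same sign. Along the boundary of a face, the numbers $K(w,b)F(b)$ and $K(w,b)$ have the same product of signs. Therefore
\begin{equation}\label{e:odd}
\text{the face condition holds}\iff\text{the face has an odd number of straight corners.}
\end{equation}

Let $\Phi:B\to\CC$, and let $K\Phi(w)=0$. The numbers $K(w,b)\Phi(b)$, in the counterclockwise order of the edges at $w$, are the successive sides of a closed polygon $\Pi_w$. Suppose $\Phi(b)$ and $\Phi(b')$ are linearly independent over $\RR$ at a corner $(b,w,b')$. The \emph{angle} $\alpha\in(0,\pi)$ of the corner is the angle between $-K(w,b)\Phi(b)$ and $K(w,b')\Phi(b')$.

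\begin{definition}\label{d:flat}
A function $\Phi:B\to\CC$ is \emph{flat} if $K\Phi=\delta_{w_1}+\ii\delta_{w_2}$ and the following hold in $\cG^\circ$:
\begin{enumerate}
\item $\Phi(b)$ and $\Phi(b')$ are linearly independent over $\RR$ at every corner $(b,w,b')$;
\item every polygon $\Pi_w$ is convex;
\item the angles of the corners of each face add up to $\pi$.
\end{enumerate}
A unit complex number $\lambda$ is \emph{admissible} for $\Phi$ if $\re(\lambda\Phi)$ has no zeros.
\end{definition}

Under condition (1), all but countably many $\lambda$ are admissible.

\begin{lemma}\label{l:signs}
Suppose $K\Phi=0$ and condition (1) hold at the white vertices considered below. Define straight corners using $\re(\lambda\Phi)$.
\begin{enumerate}
\item $\Pi_w$ is convex if and only if, for every admissible $\lambda$, exactly two corners at $w$ are not straight.
\item Consider a face satisfying the face condition. Its angles add up to $\pi$ if and only if it has exactly one straight corner for every admissible $\lambda$. In this case the polygons turn in the same direction at all corners of the face.
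\end{enumerate}
In particular, all the polygons of a flat function have the same orientation.
\end{lemma}

\begin{proof}
For uniformly random $\lambda$, a corner of angle $\alpha$ is straight with probability $\alpha/\pi$. The condition in (1) therefore implies that the exterior angles of $\Pi_w$ add up to $2\pi$ in absolute value, which forces a closed polygon to be convex. The converse is clear.

The equivalence in (2) follows in the same way, since by \eqref{e:odd} there is always at least one straight corner, and their number is locally constant near an admissible $\lambda$. By the face condition, the product of $-K(w,b')\Phi(b')/(K(w,b)\Phi(b))$ over the corners of the face is negative. Hence $\sum\pm\alpha\equiv\pi \pmod{2\pi}$, where the signs record the directions of the turns. If $\sum\alpha=\pi$, all signs agree.

The last assertion follows because $\cG^\circ$ is connected.
\end{proof}

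\section{A Koebe Inequality for Perfect Matchings}\label{s:koebe}

In this section, we show that if an edge is correlated with the height change along a curve, then the dimers on that curve carry a definite amount of information about the edge. The Cauchy--Schwarz inequality gives this only when the height change has bounded variance, and we need it without any such bound.

Let $\Gamma$ be any finite weighted plane bipartite graph that has a perfect matching. A \emph{curve} avoids the vertices, has its endpoints in faces, and crosses edges transversally finitely many times. Let $\sigma_L(e)$ be the number of crossings of $e$ by a curve $L$, counted positively when the white end is on the left and negatively otherwise. Put
\[
X_L=\sum_e\sigma_L(e)\one_e .
\]
For two perfect matchings, $X_L(M)-X_L(M')$ is a sum of terms $\pm1$, one for each loop of $M\triangle M'$ that separates the endpoints of $L$. Thus, up to an additive constant, $X_L$ depends only on the endpoints; it is the height change along $L$.

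\begin{lemma}\label{l:real}
Let $X=X_L$ for a curve from $p$ to $q$, and let $Z(z)=\sum_M\nu(M)z^{X(M)}$.
\begin{enumerate}
\item All zeros of $Z$ in $\CC\setminus\{0\}$ are real and negative.
\item Let $e$ be an edge bordering the face that contains $p$. For independent random perfect matchings $M,M'$, let $\mathcal E$ be the event that $M\triangle M'$ has a loop through $e$ separating $p$ from $q$. Let $\mathcal E'\subset\mathcal E$ be the event that no other loop separates them. Then
\[
\Cov(\one_e,X)=\tfrac{\epsilon}{2}\,\PP(\mathcal E),\qquad
\PP(\mathcal E')\le 2\exp(-2\Var X)\,\PP(\mathcal E),
\]
where the sign $\epsilon$ does not depend on $q$.
\end{enumerate}
\end{lemma}

Part (1) is an annular counterpart of the Harnack property in \cite{KOS}, and we do not claim it as new. Its proof is needed for part (2).

\begin{proof}
Let $e$ border the face of $p$. Write $Z=Z_0+Z_1$, where $Z_1$ counts the matchings that contain $e$. Let $\ell$ range over the cycles through $e$ that separate $p$ from $q$, and let $Z_\ell$ be the analogue of $Z$ for $\Gamma$ with the vertices of $\ell$ deleted.

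Each $\ell$ is the union of two matchings, whose crossing counts are $k(\ell)$ and $k(\ell)+1$ for some integer $k(\ell)$. The count of the one containing $e$ exceeds the other by $\epsilon=\pm1$, and $\epsilon$ depends only on the side of $e$ on which the face of $p$ lies. In a pair $(M,M')$ with $e\in M\setminus M'$, exchange the two matchings along the loop through $e$. The terms in which this loop does not separate $p$ from $q$ cancel, and we obtain
\begin{equation}\label{e:swap}
Z_1(z)Z_0(z')-Z_0(z)Z_1(z')=\epsilon(z-z')\sum_\ell\nu(\ell)(zz')^{k(\ell)}Z_\ell(z)Z_\ell(z').
\end{equation}

We prove (1) by induction on the number of edges. There are no positive zeros. Suppose $Z(z)=0$ with $z\notin\RR$, and take $z'=\bar z$. The left side of \eqref{e:swap} vanishes, so $Z_\ell(z)=0$ for all $\ell$. By induction every $Z_\ell$ vanishes identically. Now \eqref{e:swap} with $z'=1$ gives $Z_1(z)Z(1)=Z(z)Z_1(1)=0$, so $Z_0(z)=Z_1(z)=0$. But one of $Z_0,Z_1$ is, up to a monomial, the nonzero generating function of a smaller graph. This is a contradiction.

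By (1), $Z(z)$ is a monomial times $\prod_j(z+t_j)$ with $t_j>0$. Hence $\Var X=\sum_jt_j/(1+t_j)^2$, and
\begin{equation}\label{e:zi}
\frac{|Z(\ii)|^2}{Z(1)^2}=\prod_j\Big(1-\frac{2t_j}{(1+t_j)^2}\Big)\le\exp(-2\Var X).
\end{equation}
The real rational function $R=\epsilon Z_1/Z$ is bounded on $(0,\infty)$. By \eqref{e:swap}, $\im R\ge0$ in the upper half-plane. Therefore $R(z)=a-\sum_jc_j/(z+t_j)$ with $a\in\RR$ and $c_j\ge0$, and
\begin{equation}\label{e:pick}
\im R(\ii)=\sum_j\frac{c_j}{1+t_j^2}\le2\sum_j\frac{c_j}{(1+t_j)^2}=2R'(1).
\end{equation}
Differentiation gives $R'(1)=\epsilon\Cov(\one_e,X)$, while \eqref{e:swap} gives $R'(1)=\PP(\mathcal E)/2$. In the expansion of $Z_\ell(\ii)Z_\ell(-\ii)$ over loop configurations, each separating loop contributes the factor $\ii+\ii^{-1}=0$. So \eqref{e:swap} also gives
\[
\frac{|Z(\ii)|^2}{Z(1)^2}\im R(\ii)=\frac{\PP(\mathcal E')}2 .
\]
Together with \eqref{e:zi} and \eqref{e:pick}, this proves (2).
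\end{proof}

\begin{lemma}\label{l:harnack}
In the setting of Lemma \ref{l:real}(2), let $e_0$ border the face containing $q$. If $\Var X\ge2$, then
\[
|\Cov(\one_e,\one_{e_0})|\le7\exp(-\Var X)\,|\Cov(\one_e,X)|.
\]
\end{lemma}

\begin{proof}
Put $q_0=q$ and $X_0=X$. Extend the curve across $e_0$ to a point $q_1$, giving $X_1=X_0\pm\one_{e_0}$. Let $\mathcal E_i,\mathcal E_i'$ be the events of Lemma \ref{l:real} for $q_i$, and let $c_i=\PP(\mathcal E_i)/2$. Then $a:=|\Cov(\one_e,\one_{e_0})|=|c_1-c_0|$.

Choose $i$ with $c_i\ge c_{1-i}$. On $\mathcal E_i\setminus\mathcal E_{1-i}$ the loop through $e$ contains $e_0$. It then borders the faces of both $p$ and $q_i$, so no other loop separates these points. Hence
\[
a\le\tfrac12\PP(\mathcal E_i')\le2\exp(-2\Var X_i)\,c_i .
\]
Since $\Var\one_{e_0}\le\frac14$, we have $2\Var X_i\ge\Var X-\frac12$. Thus $a\le2\exp(\frac12-\Var X)(c_0+a)$. The factor in front of $c_0+a$ is less than $\frac12$, and $4\exp(\frac12)<7$.
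\end{proof}

The next proof imitates Loewner's method: we slit the plane along the curve and follow the variance of the height, which plays the role of the logarithm of the conformal radius.

\begin{theorem}\label{t:koebe}
Let $L$ be a curve, let $\mathcal F_L$ be the $\sigma$-field generated by the edges it crosses, and let $e_0$ be an edge. Put $J=\Var\big(\EE[\one_{e_0}\mid\mathcal F_L]\big)$. For every integer $T\ge2$,
\[
|\Cov(\one_{e_0},X_L)|\le2\sqrt{TJ}+14\sum_{k\ge T}(k+1)\exp(-k).
\]
In particular, $|\Cov(\one_{e_0},X_L)|\le C\sqrt{J\log(1/J)}$ for a universal constant $C$.
\end{theorem}

\begin{proof}
Fix a point $q$ in a face bordering $e_0$. Let $Y,Y'$ be the crossing counts of curves from the initial and final points of $L$ to $q$. Then $X_L-Y+Y'$ is constant, and $X_L$ is $\mathcal F_L$-measurable. By symmetry it suffices to bound $|\Cov(\EE[\one_{e_0}\mid\mathcal F_L],Y)|$ by half of the right side.

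Let $p$ be the initial point of $L$, and let $e_1,\dots,e_m$ be the edges crossed, in order. Let $\mathcal F_j$ be generated by the first $j$ of them, and put
\[
U_j=\EE[\one_{e_0}\mid\mathcal F_j],\qquad N_j=\EE[Y\mid\mathcal F_j],\qquad V_j=\Var(Y\mid\mathcal F_j).
\]
The covariance to be bounded is $\sum_j\EE[\Delta U_j\Delta N_j]$, where $\Delta$ denotes the increment from $j-1$ to $j$. We have $\sum_j\EE(\Delta U_j)^2=J$. Conditioning at the first time that $V_j<k$ gives
\begin{equation}\label{e:stop}
\sum_j\EE\big[(\Delta N_j)^2;\,V_{j-1}<k\big]\le k .
\end{equation}

Given $\mathcal F_{j-1}$, the rest of the matching is the dimer model on the graph obtained by deleting $e_1,\dots,e_{j-1}$ and the ends of those that are present. Either $\one_{e_j}$ is then deterministic, or $e_j$ borders the face of $p$ in this graph. The increments $\Delta U_j$ and $\Delta N_j$ are the conditional covariances of $\one_{e_j}$ with $\one_{e_0}$ and with $Y$, multiplied by a common factor. Lemma \ref{l:harnack} therefore gives
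\[
|\Delta U_j|\le7\exp(-V_{j-1})|\Delta N_j|\qquad\text{when }V_{j-1}\ge2 .
\]
By \eqref{e:stop}, the terms with $k\le V_{j-1}<k+1$ contribute at most $7(k+1)\exp(-k)$ for each $k\ge T$. By the Cauchy--Schwarz inequality and \eqref{e:stop}, the terms with $V_{j-1}<T$ contribute at most $\sqrt{TJ}$.
\end{proof}

For curves in $\cG$, we write $L\to\infty$ if each fixed edge is eventually not crossed by $L$.

\begin{corollary}\label{c:dec}
Let $\mu$ be an extremal Gibbs measure on $\cG$, and let $S$ be a finite set of edges. Then $\Cov_\mu(\one_{S\subset M},X_L)\to0$ as $L\to\infty$.
\end{corollary}

\begin{proof}
We may assume $\mu(S\subset M)>0$. By tail-triviality and backward martingale convergence, $\mu$ is a weak limit of dimer measures on finite subgraphs. For $S'\subset S$, the measure $\mu'=\mu(\cdot\mid S'\subset M)$ is also such a limit, and it is also tail-trivial. Both sides of the inequality in Theorem \ref{t:koebe} are continuous in the joint law of finitely many edges, so the inequality holds for $\mu'$.

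Tail-triviality gives $J\to0$ as $L\to\infty$. Hence $\Cov_{\mu'}(\one_{e},X_L)\to0$ for $e\in S$; that is,
\[
\EE[X_L\mid S'\cup\{e\}\subset M]-\EE[X_L\mid S'\subset M]\to0 .
\]
Add the edges of $S$ one at a time and sum.
\end{proof}

\section{Inverse Matrices of Extremal Measures}\label{s:inv}

In this section, $\mu$ is a nondegenerate extremal Gibbs measure. We construct its kernel, find the boundary condition that the kernel satisfies at infinity, and show that $\Phi_\mu$ is flat.

\begin{lemma}\label{l:flex}
Let $w\ne w'$ be white vertices and let $b\ne b'$ be black vertices. Almost surely, $M$ differs in finitely many edges from a perfect matching of $\cG\setminus\{w,w',b,b'\}$. In particular $\mu(e)>0$ for every edge $e$.
\end{lemma}

\begin{proof}
Direct the edges of $M$ from white to black, and all other edges from black to white. It suffices to find two vertex-disjoint directed paths from $\{w,w'\}$ to $\{b,b'\}$. If there are none, Menger's theorem gives a vertex meeting all directed paths between these sets. All such paths then use the dimer $m$ at that vertex. The vertices reachable from $\{w,w'\}$ without using $m$ form a cut $U$, and $M\cap\partial U\subset\{m\}$.

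Let $\mathcal U(M)$ be the set of cuts that contain $w,w'$, omit $b,b'$, and satisfy $|M\cap\partial U|\le1$. It is compact in the product topology. All edges of $\partial U$ have their white end in $U$, so changing $M$ along a finite alternating cycle does not change $|M\cap\partial U|$. Thus $\mathcal U(M)$ is tail-measurable. If it were nonempty with positive probability, its lexicographically least element would almost surely equal a deterministic cut. This contradicts nondegeneracy.

For the last assertion, apply the result to the ends of $e$ and of an edge disjoint from $e$, and use the Gibbs property.
\end{proof}

\begin{lemma}\label{l:approx}
There is an approximating sequence of connected subgraphs $\cG_n\subset\cG$ whose dimer measures converge to $\mu$, and in which every edge lies in a perfect matching.
\end{lemma}

\begin{proof}
Let $E_n$ be finite edge sets increasing to all of $\cG$. For almost every $\eta$, the laws of $M$ given $M=\eta$ off $E_n$ converge to $\mu$. Fix such an $\eta$, keep the edges of positive conditional probability, and let $\cG_n$ be the component of $w_1$. By Lemma \ref{l:flex}, it contains any given finite subgraph for large $n$. The conditional law of $M\cap\cG_n$ is the dimer measure of $\cG_n$. The vertices outside $\cG_n$ are matched among themselves by $\eta$, so each cycle of $\cG_n$ encloses an even number of them. Hence the restriction of $K$ to $\cG_n$ is Kasteleyn.
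\end{proof}

\begin{proposition}\label{p:kernel}
The measure $\mu$ has a unique kernel $A$. For every approximating sequence whose dimer measures converge to $\mu$, we have $K_n^{-1}\to A$ pointwise. Moreover:
\begin{enumerate}
\item If $b\ne b'$ lie on a common face and $w\ne w'$ lie on a common face, the minor of $A$ with rows $b,b'$ and columns $w,w'$ is nonzero.
\item For every pair $(b,w)$ there is a set $S$ of at most three edges such that $A(b,w)$ is an entry of $A_S$ with nonzero cofactor, and every other entry is indexed by a pair at smaller graph distance.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A_n=K_n^{-1}$. By Jacobi's identity, (K2) and (K3), the absolute value of the minor of $A_n$ in (1) is the ratio of the partition functions of $\Gamma_n\setminus\{w,w',b,b'\}$ and $\Gamma_n$. By Lemma \ref{l:flex}, some fixed finite modification turns $M$ into a perfect matching of $\cG\setminus\{w,w',b,b'\}$ on a cylinder event of positive probability. This modification is injective and changes the weight by a fixed factor. Therefore
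\begin{equation}\label{e:minor}
\text{each minor of $A_n$ as in (1) stays away from $0$ as $n\to\infty$.}
\end{equation}

We prove the convergence of $A_n(b,w)$, together with (2), by induction on the distance $d$ from $b$ to $w$. If $d=1$, then $A_n(b,w)\to\mu(wb)/K(w,b)\ne0$, and we take $S=\{wb\}$. For $d\ge3$ it suffices to find $S$ as in (2). Indeed, $\det(A_n)_S$ converges by \eqref{e:det}, and we can solve for the entry $A_n(b,w)$.

Let $b,w',b',\dots,b'',w$ be a geodesic, where $b''=b'$ if $d=3$. If $A(b'',w')\ne0$, take $S=\{w'b,wb''\}$. This covers $d=3$.

Suppose now that $d\ge5$ and $A(b'',w')=0$. Let $w^*$ be a neighbor of $b'$ next to $w'$ in the cyclic order. Around the white vertex preceding $b''$ on the geodesic, let $b^*$ be a neighbor next to $b''$. All pairs in $\{b'',b^*\}\times\{w',w^*\}$ are at distance at most $d-2$. By induction and \eqref{e:minor}, the corresponding minor of $A$ is nonzero, so $A(b'',w^*)\ne0$. Take $S=\{w'b,w^*b',wb''\}$. The cofactor of $A(b,w)$ is $A(b',w')A(b'',w^*)\ne0$, and all other entries have distance at most $d-2$.

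This completes the induction. The limit $A$ is a kernel by local finiteness, and (1) follows from \eqref{e:minor}. By (2) and induction on the distance, every kernel of $\mu$ equals $A$.
\end{proof}

For a curve $L$, define
\[
H_L(b,w)=\sum_{e=w'b'}\sigma_L(e)\,A(b,w')K(w',b')A(b',w).
\]

\begin{proposition}\label{p:flux}
For all $b$ and $w$, we have $H_L(b,w)\to0$ as $L\to\infty$.
\end{proposition}

\begin{proof}
Let $S=\{w^ib^i\}$ be given by Proposition \ref{p:kernel}(2), and let $C_{ij}$ be the cofactors of $A_S$. Suppose $L$ crosses no edge of $S$. Expanding $\det A_{S\cup\{e\}}$ along the row and column of $e$, and summing over $e$, gives
\[
\Cov_\mu(\one_{S\subset M},X_L)=-\prod_iK(w^i,b^i)\cdot\sum_{i,j}C_{ij}H_L(b^i,w^j).
\]
The left side tends to $0$ by Corollary \ref{c:dec}. The claim follows by induction on the distance from $b$ to $w$.
\end{proof}

\begin{proposition}\label{p:flat}
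The function $\Phi_\mu=A(\cdot,w_1)+\ii A(\cdot,w_2)$ is flat.
\end{proposition}

\begin{proof}
The normalization follows from $KA=I$, and Definition \ref{d:flat}(1) follows from Proposition \ref{p:kernel}(1). Fix an admissible $\lambda$. By Lemma \ref{l:signs}, it remains to show that, for $F=\re(\lambda\Phi_\mu)$, each white vertex of $\cG^\circ$ has exactly two corners that are not straight, and each face has exactly one straight corner.

Define $F_n$ in the same way from the inverse Kasteleyn matrix of the graph $\cG_n$ of Lemma \ref{l:approx}. For large $n$, the graph $\cG_n^\circ$ is connected, and $F_n$ has the same signs as $F$ on any given finite set.

A connected bipartite graph in which every edge lies in a perfect matching still has a perfect matching after any one white and any one black vertex are deleted \cite[Theorem 4.1.1]{LoP}. So every cofactor of its Kasteleyn matrix is a nonzero polynomial in the weights. After a small perturbation of the weights of $\cG_n$ and of $\lambda$, we may therefore assume that $F_n$ has no zeros, without changing its signs on the given finite set.

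Let $\cG_n^\circ$ have $n_W$ white vertices, $n_W+2$ black vertices and $n_E$ edges. By Euler's formula it has $n_E-2n_W$ faces. By (K1), (K2) and \eqref{e:odd}, each face has a straight corner. On the other hand, $KF_n=0$ at every white vertex of $\cG_n^\circ$, so at least two corners there are not straight. There are thus at most $n_E-2n_W$ straight corners. Both counts must be exact, which proves the claim.
\end{proof}

\section{Temperley Boundary Conditions for a Flat Function}\label{s:temp}

In this section, we attach boundary conditions to a flat function and show that they recover the extremal measure.

\subsection{An argument principle}
Let $\theta$ be a complex-valued flow with zero divergence on a finite connected plane graph. There is a function on the faces whose increments across edges are given by $\theta$. Its values around a vertex $v$ form a closed polygon $\cP_v$, whose sides are the flows out of $v$ in counterclockwise order.

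\begin{lemma}\label{l:arg}
The signed areas of the polygons $\cP_v$ add up to $0$. Suppose that each $\cP_v$ with $v\ne o$ is either contained in a line or strictly convex, and that the strictly convex ones have the same orientation. Then each of the latter lies in the convex hull of $\cP_o$.
\end{lemma}

\begin{proof}
Each edge gives a segment that is traversed once in each direction. So the winding numbers of the polygons about a generic point add up to $0$. Integrating gives the first assertion. For the second, $\cP_o$ has nonzero winding number about every generic point inside one of the strictly convex polygons.
\end{proof}

For a real function $D$ on the white vertices, let $\theta_D$ be the flow that sends $D(w)K(w,b)\Phi(b)$ from $w$ to $b$. Its divergence is $D(w)\,K\Phi(w)$ at $w$, and $-(DK)(b)\,\Phi(b)$ at $b$. Its polygons at black vertices are contained in lines. Its polygon at $w\ne w_1,w_2$ is a translate of $D(w)\Pi_w$, which is a point or has the orientation of $\Pi_w$.

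\subsection{Construction of the finite graphs}
A \emph{domain} is a finite connected subgraph $\Lambda\subset\cG$ that contains all edges at each of its white vertices, and whose bounded faces are faces of $\cG$. Any finite connected subgraph lies in a domain: add the edges at its white vertices, and then everything inside its bounded faces. In this section we only use domains so large that they contain all faces at $w_1,w_2$ and that $\Lambda^\circ$ is connected.

Let $\Phi$ be flat and let $\lambda$ be admissible. Write $\lambda\Phi=F+\ii\tilde F$ with $F,\tilde F$ real, and put $\psi=\tilde F/F$. Straight corners are defined using $F$.

\begin{definition}\label{d:temp}
Traverse the boundary of the unbounded face of $\Lambda$ in a fixed direction. At each straight corner $(b,w,b')$, add a white vertex $c$ in the unbounded face, joined to $b$ and $b'$ so that $b,w,b',c$ bound a face. We call $c$ a \emph{cap}. Then add one black vertex $b_\infty$, joined to all the caps. Set
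\[
K(c,b)=\frac1{F(b)},\qquad K(c,b')=-\frac1{F(b')},\qquad K(c,b_\infty)=\psi(b')-\psi(b).
\]
The resulting graph $\hat\Lambda$, with matrix $\hat K$ and weights $|\hat K|$, is said to have the \emph{Temperley boundary condition} defined by $(\Phi,\lambda)$.
\end{definition}

Extend $\Phi$ by $\lambda\Phi(b_\infty)=\ii$. Then $\hat K\Phi=\delta_{w_1}+\ii\delta_{w_2}$ on all of $\hat\Lambda$. The polygon $\lambda\Pi_c$ is the triangle with sides
\[
1+\ii\psi(b),\qquad-1-\ii\psi(b'),\qquad\ii(\psi(b')-\psi(b)).
\]
It is not contained in a line, by Definition \ref{d:flat}(1).

\begin{lemma}\label{l:cap}
The matrix $\hat K$ is square, invertible and Kasteleyn, and
\[
\hat K^{-1}(\cdot,w_1)+\ii\hat K^{-1}(\cdot,w_2)=\Phi .
\]
All the polygons $\Pi_w$, including those of the caps, have the same orientation.
\end{lemma}

\begin{proof}
Let $\Lambda^\circ$ have $n_W$ white vertices, $n_B$ black vertices and $n_E$ edges. By Lemma \ref{l:signs} it has $n_E-2n_W$ straight corners, with exactly one in each of its $n_E-n_W-n_B+1$ bounded faces. So there are $n_B-n_W-1$ caps, and $\hat K$ is square.

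There is at least one cap. Indeed, if $DK=0$ on $\Lambda^\circ$, the area identity of Lemma \ref{l:arg} for $\theta_D$ gives $D=0$. So the matrix of $\Lambda^\circ$ has rank $n_W$. It annihilates $F$ and $\tilde F$, and hence $n_B\ge n_W+2$.

The face $b,w,b',c$ has exactly one straight corner, so it satisfies the face condition by \eqref{e:odd}. Since it has only two corners, it then has exactly one straight corner for every admissible value of $\lambda$. By Lemma \ref{l:signs}(2), $\Pi_c$ has the orientation of $\Pi_w$. It follows that $\psi(b')-\psi(b)$ has the same sign at all caps.

For the faces at $b_\infty$, apply \eqref{e:odd} to $F+\varepsilon\tilde F$ with $\varepsilon>0$ small. The corners of $\Lambda$ in these faces are not straight. At each cap, exactly one of the two corners next to the edge $cb_\infty$ is straight, and it lies on the same side of that edge for all caps. So each face at $b_\infty$ has exactly one straight corner. By (K1), $\hat K$ is Kasteleyn.

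Finally, suppose $D\hat K=0$ with $D$ real. Then $D(w_1)+\ii D(w_2)=D\hat K\Phi=0$, so $\theta_D$ has zero divergence. The area identity gives $D=0$. Thus $\hat K$ is invertible, and the formula for its two columns follows.
\end{proof}

\subsection{Infinite-volume limits}

\begin{theorem}\label{t:class}
Let $\Phi$ be flat, let $\lambda$ be admissible, and let $\Lambda_n$ be domains exhausting $\cG$. Let $\mu_n$ be the dimer measure of $\hat\Lambda_n$, and let $A_n$ be its inverse Kasteleyn matrix.
\begin{enumerate}
\item Each entry of $A_n$ is bounded in $n$. Every pointwise limit point $A$ is a kernel of a Gibbs measure, and satisfies $A(\cdot,w_1)+\ii A(\cdot,w_2)=\Phi$.
\item If $\Phi=\Phi_\mu$ for a nondegenerate extremal Gibbs measure $\mu$, then $\mu_n\to\mu$. In particular, $\mu$ is determined by $\Phi_\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a black vertex $b$. Put $D_n=A_n(b,\cdot)$ and $\theta_n=\theta_{D_n}$. By Lemma \ref{l:cap}, $D_n(w_1)+\ii D_n(w_2)=\Phi(b)$. So the divergence of $\theta_n$ is supported on $\{b,w_1,w_2\}$ and does not depend on $n$.

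(1) Fix a finitely supported flow $\theta^*$ on $\cG$ with this divergence, and apply the area identity to $\theta_n-\theta^*$. The signed area of a closed polygon with sides $z_1,z_2,\dots$ is the quadratic form $\frac12\sum_{j<k}\im(\bar z_jz_k)$. Evaluated on $\theta_n$, this form vanishes at black vertices, does not depend on $n$ at $w_1$ and $w_2$, and equals $D_n(w)^2$ times the signed area of $\Pi_w$ elsewhere. Subtracting $\theta^*$ adds terms that are affine in the values of $D_n$ on a fixed finite set $W_0$. Hence
\[
\sum_{w\ne w_1,w_2}D_n(w)^2\operatorname{area}(\Pi_w)\le C\Big(1+\max_{W_0}|D_n|\Big),
\]
with $C$ independent of $n$. This bounds $D_n$ on $W_0$, and then at each white vertex. If $A_n\to A$ along a subsequence, then by \eqref{e:det} the measures $\mu_n$ converge along it, and the limit is a Gibbs measure with kernel $A$.

(2) Let $A$ be the kernel of $\mu$, and put $D=A(b,\cdot)$. Then $D=D_n$ at $w_1$ and $w_2$. Let $L_n$ be a closed curve in the unbounded face of $\Lambda_n$ that runs close to its boundary. It crosses exactly the edges of $\cG$ with a black end in $\Lambda_n$ and a white end outside. Add these edges to $\hat\Lambda_n$, with each white end replaced by $b_\infty$. The result is a plane graph, since the caps sit at white vertices of the boundary walk and the new edges leave from black ones.

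Regard $\theta_D$ and $\theta_n$ as flows on this graph, where $\theta_D$ vanishes on the edges at caps and $\theta_n$ vanishes on the new edges. Their difference has zero divergence away from $b_\infty$, and hence everywhere. It satisfies the hypotheses of Lemma \ref{l:arg} with $o=b_\infty$. Therefore, for each white vertex $w$ of $\Lambda_n^\circ$, a translate of $(D(w)-D_n(w))\Pi_w$ lies in the convex hull of $\cP_{b_\infty}$.

Now project by $z\mapsto\re(\lambda z)$. The sides of $\cP_{b_\infty}$ that come from $\theta_n$ project to $0$, because $\lambda\Phi(b_\infty)=\ii$. A sum of consecutive sides that come from $\theta_D$ equals
\[
\pm\big(H_L(b,w_1)+\ii H_L(b,w_2)\big)
\]
for an arc $L$ of $L_n$. By Proposition \ref{p:flux}, the length of the projection of $\cP_{b_\infty}$ tends to $0$. The projection of $\Pi_w$ has a fixed positive length, so $D_n(w)\to D(w)$. Thus $A_n\to A$, and $\mu_n\to\mu$ by \eqref{e:det}.
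\end{proof}

\section{Hyperbolic Double Circle Packings}\label{s:hyp}

In this section, we build extremal measures from the wired spanning forests of a family of nonreversible random walks.

\begin{assumption}\label{a:hyp}
The graph $G=(V,E)$ is simple, $3$-connected, nonamenable and properly embedded in the plane, with bounded vertex and face degrees. Its dual is $G^+=(V^+,E^+)$. Their superposition $\ol G$ has black vertices $V\cup V^+$, one white vertex for each edge of $G$, and unit weights.
\end{assumption}

Since $G$ is transient, it has a double circle packing filling the unit disk $\HH^2$ \cite{He,HN}, and we draw $\ol G$ accordingly. The faces of $\ol G$ are quadrilaterals, indexed by the set $Q$ of incident pairs $(x,f)\in V\times V^+$. The face $(x,f)$ has diameter at most twice the sum of the radii of the circles of $x$ and $f$. By an area bound, the Euclidean diameters of the faces are square-summable. Two faces meet in at most a vertex or an edge, so $\ol G$ is $3$-connected, and the preceding sections apply to it.

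Orient each edge $xy$ of $G$. Let $w$ be its white vertex, and let $f$ and $f'$ be the faces on its left and right. Put
\[
K(w,x)=K(w,f)=1,\qquad K(w,y)=K(w,f')=-1 .
\]
For a positive function, the straight corners at $w$ lie in $(x,f)$ and $(y,f')$. Each face of $\ol G$ has exactly one straight corner, so $K$ is Kasteleyn. The equation $KF=0$ says that $F|_V$ and $F|_{V^+}$ are conjugate harmonic functions. Define
\[
\mathcal H=\{F:V\cup V^+\to\RR:\ KF=0,\ 0<\inf F\le\sup F<\infty\}.
\]

\begin{theorem}\label{t:hyp}
Suppose Assumption \ref{a:hyp} holds.
\begin{enumerate}
\item For each $F\in\mathcal H$ and all but countably many $\xi\in\partial\HH^2$, the measure $\mu_{F,\xi}$ of Definition \ref{d:mu} is a nondegenerate extremal Gibbs measure.
\item If $\mu_{F,\xi}=\mu_{F',\xi'}$, then $F'/F$ is constant and $\xi=\xi'$.
\item The cone $\mathcal H$ is infinite-dimensional.
\end{enumerate}
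\end{theorem}

\subsection{A random walk on the faces}
Fix $F\in\mathcal H$, and put $\ell_w=F(x)+F(f)=F(y)+F(f')$. The walk leaves a face through one of the two edges of its straight corner:
\[
P\big((x,f),(x,f')\big)=\frac{F(f)}{\ell_w},\qquad P\big((x,f),(y,f)\big)=\frac{F(x)}{\ell_w},
\]
and likewise from $(y,f')$ with the orientation of $xy$ reversed. For a function $\psi$ on the black vertices, put $m_\psi(x,f)=\psi(x)-\psi(f)$. Direct substitution gives
\begin{equation}\label{e:local}
m_\psi(x,f')-\frac{F(f)}{\ell_w}m_\psi(x,f)-\frac{F(y)}{\ell_w}m_\psi(y,f')=\frac{K(F\psi)(w)}{\ell_w}.
\end{equation}
Reversing $xy$ gives the corresponding identity at $(y,f)$, with the opposite sign on the right. Thus, with $g=K(F\psi)$,
\begin{equation}\label{e:source}
m_\psi-m_\psi P=s_g:=\sum_w\frac{g(w)}{\ell_w}\big(\delta_{(x,f')}-\delta_{(y,f)}\big).
\end{equation}
Taking $\psi=\one_V/F$ shows that $\pi(x,f)=1/F(x)$ is an invariant measure, bounded away from $0$ and $\infty$. The \emph{reversed walk} is the time reversal with respect to $\pi$.

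Each edge of $\ol G$ is crossed by a transition whose probability is bounded below. The dual of $\ol G$ has bounded degree and is roughly isometric to $G$, so it is nonamenable. Cheeger's inequality \cite[Chapter 6]{LP} gives $\kappa>0$ such that, for real $\phi\in l^2(Q)$,
\begin{equation}\label{e:gap}
\langle\phi,(I-P)\phi\rangle_\pi=\frac12\sum_{q,q'}\pi(q)P(q,q')\big(\phi(q)-\phi(q')\big)^2\ge\kappa\|\phi\|_\pi^2 .
\end{equation}
Let $\sG=\sum_{j\ge0}P^j$ be the Green's function.

\begin{lemma}\label{l:walk}
The following hold for the walk $(Y_j)$ and for the reversed walk.
\begin{enumerate}
\item $\sG$ is bounded on $l^2(Q)$. In particular, for $\phi\in l^2(Q)$, the expectation $\EE_q\sum_j|\phi(Y_j)|$ is finite and tends to $0$ as $q\to\infty$.
\item The walk converges almost surely to a point of $\partial\HH^2$. The Euclidean diameter of its trace tends to $0$ in probability as its starting face tends to infinity.
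\item For $k\ge1$, the sum of $\sG(q',q)$ over the faces $q'$ within distance $k$ of $q$ is at most $Ck$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_0=(I+P)/2$. Since $P$ is a contraction on $l^2(\pi)$, \eqref{e:gap} gives $\|P_0\|^2\le1-\kappa/2$. As $\sG=\frac12\sum_jP_0^j$, (1) follows. Applying (1) to the diameters of the faces gives (2). For (3), the sum of $P_0^j(q',q)$ over the ball is at most a constant, by invariance of $\pi$. It is also at most $C^k\|P_0\|^j$, by the Cauchy--Schwarz inequality. Sum the smaller of the two bounds over $j$.
\end{proof}

Call $\xi\in\partial\HH^2$ \emph{regular} for $F$ if, from every starting face, both walks converge to $\xi$ with probability $0$. All but countably many points are regular.

\subsection{Spanning forests and perfect matchings}
Let $\Lambda_n$ be domains exhausting $\ol G$, and let $Q_n$ be the set of bounded faces of $\Lambda_n$. Let $\fF_n$ be a random choice of one transition, or \emph{arrow}, from each $q\in Q_n$, with no cycles and with probability proportional to the product of the transition probabilities. Wilson's algorithm \cite{Wil} generates $\fF_n$ from loop-erased independent walks, one from each face, taken in any order.

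Use the same walks for all $n$. By transience, $\fF_n$ converges almost surely to the forest $\fF$ given by Wilson's algorithm rooted at infinity, as in \cite[Section 5]{BLPS}. The \emph{branch} of a face is the path of arrows starting from it. The branches of a given face in $\fF$ and in all the $\fF_n$ lie in the traces of a fixed finite set of these walks.

Fix a regular point $\xi$ and a path $R$ in $\ol G$ converging to $\xi$. By Lemma \ref{l:walk}(2), each walk almost surely crosses $R$ only finitely often.

\begin{definition}\label{d:mu}
Let $e=wb$ be an edge not crossed by an arrow of $\fF$. Let $\gamma_e$ consist of the dual edge of $e$ and the branches of the two faces adjacent to $e$. Put $e\in M$ if a path from $w$ that eventually follows $R$ crosses $\gamma_e$ an even number of times, counted with multiplicity. Edges crossed by arrows are not in $M$. Let $\mu_{F,\xi}$ be the law of $M$.
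\end{definition}

The parity does not depend on the choice of the path or of $R$, because the branches stay away from $\xi$. Let $r_n$ be the last vertex of $R$ before it first uses an edge outside $\Lambda_n$. This is a black vertex on the unbounded face. Let $\Lambda_n'$ be $\Lambda_n$ with the caps of Definition \ref{d:temp} for the function $F$, but without $b_\infty$. Put $\Gamma_n=\Lambda_n'\setminus\{r_n\}$. Its matrix is Kasteleyn by \eqref{e:odd}, (K1) and (K2).

\begin{lemma}\label{l:bij}
The graphs $\Gamma_n$ form an approximating sequence, and their dimer measures converge to $\mu_{F,\xi}$. In particular, $\mu_{F,\xi}$ is a Gibbs measure.
\end{lemma}

\begin{proof}
This is a form of the correspondence in \cite{KS}. Give each face created by a cap an independent arrow across one edge of its straight corner, by the rule defining $P$. No arrow enters these faces. The arrows then form a spanning tree of the dual of $\Lambda_n'$, directed toward the unbounded face.

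By planar duality, such configurations correspond to the spanning trees $\mathcal T$ of $\Lambda_n'$ in which each white vertex has exactly one edge with $K>0$ and one with $K<0$. Put $N(w,b)=K(w,b)F(b)/\ell_w$, with $\ell_c=1$ at caps. The weight of the configuration is $\prod_{wb\in\mathcal T}|N(w,b)|$. Let $\mathcal Z>0$ be the total weight. Root $\mathcal T$ at $r_n$, and match each white vertex to its child. This gives a perfect matching $M_n$ of $\Gamma_n$.

At each white vertex, the values $|N(w,b)|$ for either sign of $K$ add up to $1$. Summing over the possible parents shows that the trees giving a matching $M$ have total weight at most $\prod_{wb\in M}|N(w,b)|$. By (K3), summing over $M$ gives $\mathcal Z\le|\det N|$, where the column $r_n$ is omitted.

Conversely, the row $w$ of $N$ equals
\[
\sum_{b,b'}|N(w,b)|\,|N(w,b')|\,(\delta_b-\delta_{b'}),
\]
summed over $K(w,b)>0>K(w,b')$. Expand $\det N$ by multilinearity. Each term contains the determinant of an incidence matrix, which is $\pm1$ for a spanning tree and $0$ otherwise. So $|\det N|\le\mathcal Z$. Equality therefore holds for every $M$, and $M_n$ has the dimer law of $\Gamma_n$.

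An edge $e=wb$ of $\mathcal T$ lies in $M_n$ if and only if $w$ and $r_n$ are in the same component of $\mathcal T\setminus e$. This is the parity rule of Definition \ref{d:mu}, applied to $\fF_n$ and to $R$ stopped at $r_n$. The walks involved cross $R$ finitely often, so $M_n\to M$ almost surely.
\end{proof}

\subsection{Extremity}
The \emph{past} of a face $q$ is the set of faces whose branches pass through $q$.

\begin{lemma}\label{l:forest}
\begin{enumerate}
\item Almost surely, every face has a finite past in $\fF$.
\item The forest $\fF$ is tail-trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Collapse $Q\setminus Q_n$ to one state $\partial$, which jumps to $q$ with probability proportional to the flux $\sum_{q'\notin Q_n}\pi(q')P(q',q)$. Let $\pi(\partial)$ be the total flux, so that $\pi$ is stationary for the collapsed chain. Run independent excursions from $\partial$ at the times of a Poisson process on $\RR$ of rate $\pi(\partial)$. Decomposing by the last visit, the excursions that hit $S\subset Q_n$ arrive at rate
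\[
c_n(S)=\sum_{q\in S}\pi(q)\,\PP_q(\text{no return to $S$ before $\partial$})=\langle\phi,(I-P)\phi\rangle_\pi ,
\]
where $\phi$ is the probability of hitting $S$ before $\partial$. By \eqref{e:gap},
\begin{equation}\label{e:capacity}
\kappa\,\pi(S)\le c_n(S)\le\pi(S).
\end{equation}

Let $\fF^t$ consist of the last step taken from each face before time $t$. By the Markov chain tree theorem \cite{AT}, it has the law of $\fF_n$. Suppose $\fF^t$ contains a path of $k$ arrows ending at $q$, and $q$ is not visited during $[0,t]$. Then no face of the path is visited during $[0,t]$, and the path also lies in $\fF^0$. By Wilson's algorithm and Lemma \ref{l:walk}(3), the expected number of such paths in $\fF^0$ is at most $Ck$. By \eqref{e:capacity}, the probability that $\fF_n$ has such a path is at most
\[
t\,\pi(q)+Ck\exp(-\kappa tk\inf\pi).
\]
Let $n\to\infty$, take $t=k^{-1/2}$, and let $k\to\infty$.

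(2) Let $\sG_n$ be the Green's function of the walk killed on leaving $Q_n$. Fix a finite set $S$ of faces and a choice $a$ of arrows on it. Take $m$ so large that $Q_m$ contains $S$ and its neighbors. Let $S'\subset Q_n\setminus Q_m$, and let $\eta$ be the arrows of $\fF_n$ on $S'$. Given $\eta$, the forest is that of the killed chain whose steps from $S'$ are prescribed by $\eta$. Let $\sG^\eta$ be its Green's function. On $Q_m\times Q_m$ we have $\sG^\eta\ge\sG_m$.

By the matrix-tree theorem, $\sG_n(q,q')$ is the total weight of the acyclic configurations on $Q_n\setminus\{q'\}$ in which the branch of $q$ ends at $q'$, divided by the partition function of $\fF_n$. The same formula holds for $\sG^\eta$, with the arrows on $S'$ fixed. Averaging over $\eta$ gives $\EE\sG^\eta\le\sG_n\le\sG$ on $Q_m\times Q_m$. Hence
\[
\EE|\sG^\eta(q,q')-\sG(q,q')|\le2\big(\sG(q,q')-\sG_m(q,q')\big),
\]
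which tends to $0$ as $m\to\infty$, uniformly in $S'$ and $n$.

Let $P^a$ be $P$ with the steps from $S$ prescribed by $a$. Again by the matrix-tree theorem,
\[
\PP(\fF_n=a\text{ on }S\mid\eta)=\prod_{q\in S}P(q,a(q))\cdot\det\big[I+(P-P^a)\sG^\eta\big]_{S\times S}.
\]
This is a fixed polynomial in finitely many entries of $\sG^\eta$, with values in $[0,1]$. So it converges in $L^1$ to a constant as $m\to\infty$, uniformly in $S'$ and $n$. Letting $n\to\infty$ and then $S'\uparrow Q\setminus Q_m$ shows that every cylinder event is independent of the tail.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hyp}(1)]
Let $\Omega_0$ be the set of acyclic arrow configurations in which all pasts are finite and all branches cross $R$ finitely often. It has full probability. If two elements of $\Omega_0$ differ at finitely many faces, their branches agree from every face outside the pasts of those faces. So the corresponding matchings differ in finitely many edges. Every tail event of $M$ therefore agrees on $\Omega_0$ with a tail event of $\fF$. By Lemma \ref{l:forest}, $\mu_{F,\xi}$ is extremal. It remains to check the two hypotheses of Lemma \ref{l:crit}.

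\emph{Edge probabilities.} Consider an edge $wx$ with $x\in V$; the case of $V^+$ is symmetric. Label the faces at $x$ as $q_1,\dots,q_k$, so that $q_i\to q_{i+1}$ is a transition and $q_k\to q_1$ crosses $wx$. By \eqref{e:capacity} with $n\to\infty$, the walk from some $q_i$ never returns to these faces with probability at least $\kappa$.

The walk can turn around any vertex of $G$ and move along any edge of $G$. Any two neighbors of $x$ are joined in $G\setminus\{x\}$ by a path of bounded length. So, with probability bounded below, the walk from $q_1$ visits $q_2,\dots,q_k$ in order and then never returns to these faces. Start Wilson's algorithm with this walk. On this event $x$ is a leaf of $\mathcal T$ attached to $w$, and hence $wx\in M_n$ for large $n$. Thus $\inf_e\mu_{F,\xi}(e)>0$.

\emph{Neighborhoods.} Join each $x\in V$ to its incident $f\in V^+$. This gives a simple quadrangulation whose faces correspond to the white vertices. Since $G$ is $3$-connected, each of its $4$-cycles bounds a face.

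If $S$ is a finite nonempty set of white vertices, its quadrilaterals form a simple bipartite plane graph with $|N(S)|$ vertices and at least $|S|+1$ faces. Euler's formula gives $|N(S)|\ge|S|+3$.

If $S$ is black, let $O$ be the interior of the union of the closed quadrilaterals of $N(S)$, so that $S\subset O$. Treating components separately, we may assume $O$ is connected. Suppose $O$ contains $v$ vertices and $j$ edges, and has $k$ boundary edges. Then
\[
v-j+|N(S)|\le1,\qquad4|N(S)|=2j+k .
\]
Hence $|N(S)|\ge v+k/2-1$. The boundary of $O$ contains a cycle surrounding a vertex, so $k\ge6$, and $|N(S)|\ge|S|+2$.
\end{proof}

\subsection{Distinctness of the measures}
Let $A_n$ be the inverse Kasteleyn matrix of $\Gamma_n$. By Proposition \ref{p:kernel}, $A_n$ converges to the kernel $A$ of $\mu_{F,\xi}$. For a finitely supported function $g$ on the white vertices, put $\psi_n=A_ng/F$, with $\psi_n(r_n)=0$.

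The equation at a cap says that $m_{\psi_n}$ vanishes at the corresponding straight corner. By \eqref{e:local}, for large $n$ we therefore have $m_{\psi_n}=s_g\sG_n$ on $Q_n$. At the remaining corners of the unbounded face, $m_{\psi_n}$ is the exit measure of the walk with signed initial distribution $s_g$. In particular,
\begin{equation}\label{e:dom}
|m_{\psi_n}|\le|s_g|\sG\in l^2(Q)\qquad\text{at all corners of }\Lambda_n .
\end{equation}
Going counterclockwise around a white vertex, every corner that is not straight leads from $V$ to $V^+$. Summing along the boundary, we see that for a black vertex $b$ on the unbounded face, $\pm\psi_n(b)$ is the exit measure of the boundary arc from $r_n$ to $b$.

\begin{lemma}\label{l:arc}
Let $R'$ be a path in $\ol G$ converging to a point $\zeta\ne\xi$ of $\partial\HH^2$. Let $b_n$ be its last vertex before it first uses an edge outside $\Lambda_n$. There is $g$ such that $|\psi_n(b_n)|\ge\frac12$ for all large $n$.
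\end{lemma}

\begin{proof}
Join $R$ and $R'$ into a two-sided path. By Lemma \ref{l:walk}(2), we can choose faces $q,q'$ near the midpoints of the two arcs of $\partial\HH^2\setminus\{\xi,\zeta\}$, such that the walk from each avoids this path with probability at least $\frac34$. A dual path from $q$ to $q'$ crosses the two-sided path an odd number of times. So for large $n$, two such avoiding walks exit $\Lambda_n$ through different arcs between $r_n$ and $b_n$. The exit measure of $\delta_q-\delta_{q'}$ thus gives either arc a mass of absolute value at least $\frac12$.

It remains to realize this exit measure by some $s_g$. If $q\to q'$ is a transition at $w$, then $\delta_q-\delta_{q'}$ is the sum of $\delta_q(I-P)$ and a multiple of $s_{\delta_w}$. The first term has exit measure $0$. For general $q,q'$, sum along a dual path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hyp}(2)]
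Use the same domains for both measures. Their inverse matrices $A_n,A_n'$ converge to the same kernel $A$. Put
\[
\rho=F'/F,\qquad\psi=Ag/F,\qquad\psi'=Ag/F'=\psi/\rho .
\]
By \eqref{e:dom}, both $m_\psi$ and $m_{\psi'}$ are in $l^2(Q)$.

Let $Y_j=(x_j,f_j)$ be the reversed walk of $F$. The vertices $x_j$ trace a path $R'$ that converges almost surely to a point other than $\xi$. When $x_{j+1}\ne x_j$, we have
\[
\psi_n(x_{j+1})-\psi_n(x_j)=m_{\psi_n}(Y_{j+1})-m_{\psi_n}(Y_j).
\]
By \eqref{e:dom}, Lemma \ref{l:walk}(1) and dominated convergence, almost surely $\lim_n\psi_n(b_n)=\lim_j\psi(x_j)$ for every $g$. By Lemma \ref{l:arc}, this limit is nonzero for some $g$, which may depend on the path. Since $\rho$ is bounded and
\[
m_\psi(x,f)=\psi'(x)\,m_\rho(x,f)+\rho(f)\,m_{\psi'}(x,f),
\]
it follows that $m_\rho(Y_j)\to0$ almost surely. But $K(F\rho)=0$, so by \eqref{e:source} the function $m_\rho/\pi$ is bounded and harmonic for the reversed walk. Hence $m_\rho=0$, and $\rho$ is constant.

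We may now assume $F'=F$. Let $r_n'$ be the root associated with $\xi'$. Then $A_n'g=A_ng-\psi_n(r_n')F$, so $\psi_n(r_n')\to0$ for every $g$. By Lemma \ref{l:arc}, $\xi'=\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hyp}(3)]
Let $\chi$ be the unit flow along an edge of $G$. By the orthogonal decomposition in \cite[Section 7]{BLPS}, $\chi$ is the sum of three flows: the gradient of a difference of two Green's functions of $G$, the dual of such a gradient on $G^+$, and the gradient of a harmonic Dirichlet function $u$. Both $G$ and $G^+$ are nonamenable with bounded degree, so the first two flows decay exponentially in the graph distance from the edge. Hence so does the third. It follows that $u$ and its harmonic conjugate $v$ are bounded. Adding a large constant to $(u,v)$ gives an element of $\mathcal H$.

As the edge varies, the gradients of these functions $u$ span a dense subspace of the gradients of harmonic Dirichlet functions on $G$. The space of harmonic Dirichlet functions on $G$ is isomorphic to that of the unit disk \cite{Hut19}, and is therefore infinite-dimensional.
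\end{proof}

\end{document}
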